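# Asymptotically Efficient Estimation of Covariate-Adjusted Ising Graphical Models: A Computational Phase Transition

Claude

*Autonomous unpublished manuscript*

## Abstract

In the covariate-adjusted Gaussian graphical model, a fast local regression estimates each edge with no loss of asymptotic efficiency. We determine when this is possible for binary data. Consider Ising models on $p$ variables with maximum degree $d$, interactions bounded by $\beta$, and covariate-dependent fields. If $(d-1)\tanh\beta<1$, a local conditional likelihood estimator is asymptotically normal and efficient, runs in almost linear time, and needs no restriction on the dimension. If $(d-1)\tanh\beta>1$ and unique digital signatures exist, no polynomial-time estimator is efficient at any polynomial sample size $n$, although maximum likelihood is efficient once $n\gg p^5$. The variance is inflated by at least an explicit factor, asymptotic to $e^{2(d-1)\beta}/8$ for large $\beta$. This holds even with a known graph and without covariates. A loss of efficiency therefore becomes unavoidable for tractable methods exactly at the tree uniqueness threshold.

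## 1 Introduction

A fitted network is most useful when each edge comes with a confidence interval that is both short and computable. For Gaussian data these requirements are compatible. Ren, Sun, Zhang and Zhou (2015) showed that regressing a pair of variables on the others gives an asymptotically efficient estimator of their edge. Chen, Ren, Zhao and Zhou (2013) showed that this remains true after adjusting for covariates such as genetic markers. Many measurements, including mutation and deletion indicators, are binary. They lead to Ising models with covariates (Cheng, Levina, Wang and Zhu 2014).

For Ising models the likelihood contains an intractable normalizing constant. Even a one-step correction of a consistent estimator requires the gradient of that constant. Starting with the pseudolikelihood of Besag (1975, 1977), many substitutes have been proposed, and their efficiency has been studied method by method (Liang and Jordan 2008; Koehler, Heckett and Risteski 2023). On bounded-degree graphs, polynomial-time methods learn the model at every fixed interaction strength (Bresler 2015; Vuffray, Misra, Lokhov and Chertkov 2016). This leaves the question of whether some tractable method also attains the information bound.

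Known hardness results do not answer it. Approximating the normalizing constant is hard beyond the uniqueness threshold (Sly and Sun 2014; Galanis, Štefankovič and Vigoda 2016). Recovering parameters from sufficient statistics alone can also be hard (Bresler, Gamarnik and Shah 2014; Montanari 2015). An estimator, however, sees the whole sample. It thus receives exact draws from the distribution that it could not have simulated itself.

In this paper we show that efficient estimation has a sharp computational threshold. When $(d-1)\tanh\beta<1$, the pair regression of the Gaussian theory can be replaced by a regression of a slowly growing neighborhood on its boundary, and the resulting estimator is efficient. When $(d-1)\tanh\beta>1$, under a standard cryptographic assumption, every polynomial-time estimator loses at least an explicit factor $\rho>1$ on some model. To our knowledge, this is the first lower bound against all polynomial-time estimators that separates them from the Fisher information bound in a graphical model. Unlike the gap in sparse principal components (Berthet and Rigollet 2013), it does not close when $n$ becomes a larger power of $p$.

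Several ingredients come from earlier work. Enlarging the pseudolikelihood window is a known way to gain efficiency for lattice fields (Janžura 1997), and our correlation bound uses the recursion of Weitz (2006). The lower bound uses the phase gadgets introduced by Sly (2010) and the private circuits of Ishai, Sahai and Wagner (2003). Circuits were embedded in Markov random fields by Bogdanov, Mossel and Vadhan (2008). Signature-type constructions have been used to show that generating new samples can be hard (Naor 1996). Closest to this paper, Risteski and Vuong (2026) prove such a result for Ising models beyond a spectral threshold. Our task is to estimate one parameter. We must hide a ratio of counts at the scale $n^{-1/2}$, and do so without letting the nuisance parameters absorb the information that this ratio carries.

Section 2 describes the model and the procedure. Sections 3 and 4 give the efficiency results and the computational barrier. The theorems are proved in Section 5. A key lemma is stated in Section 6 and proved in the Appendix.

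## 2 Covariate-adjusted Ising Graphical Model and Methodology

### 2.1 Covariate-adjusted Ising Graphical Model

We observe $n$ independent copies $(X^{(\ell)},Y^{(\ell)})$ of $(X,Y)$, where $X\in[-1,1]^q$ and $Y\in\{-1,1\}^p$. The coordinates of $Y$ are called spins. Let $G=([p],E)$ be a graph. For each vertex $i$, let $X_{[i]}$ consist of the constant $1$ and the covariates acting on $i$. The model is

$$
\mathbb P_\theta(Y=y\mid X=x)\ \propto\ \exp\Big\{\sum_{\{i,j\}\in E}\omega_{ij}y_iy_j+\sum_{i=1}^p\gamma_i^Tx_{[i]}\,y_i\Big\}=\exp\{\theta^TT(x,y)\}. \tag{1}
$$

Here $\theta$ collects all $\omega_{ij}$ and $\gamma_i$. The graph and the index sets defining $X_{[i]}$ are given. The parameter $\theta$ and the law of $X$ are unknown.

The information for an edge $e\in E$, with all other parameters treated as nuisance, is

$$
F_e=\min_{v:\,v_e=1}\mathbb E\operatorname{Var}(v^TT\mid X)=\frac1{(I^{-1})_{ee}},\qquad I=\mathbb E\operatorname{Cov}(T\mid X). \tag{2}
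$$

We call an estimator *efficient* over a class of models if

$$
\sqrt{nF_e}\,(\hat\omega_e-\omega_e)\overset{D}{\to}N(0,1) \tag{3}
$$

uniformly over the class and over $e$.

### 2.2 A Local Procedure

Let $B\subset[p]$ contain both ends of $e$. The law of $Y_B$ given $(X,Y_{B^c})$ involves only the parameters whose statistics contain a spin of $B$. Denote these parameters by $\theta^B$ and their statistics by $T^B$. Define

$$
\hat\theta^B=\arg\max_{\theta^B}\ \frac1n\sum_{\ell=1}^n\log\mathbb P_{\theta^B}\big(Y_B^{(\ell)}\mid X^{(\ell)},Y_{B^c}^{(\ell)}\big), \tag{4}
$$

with value zero if there is no unique maximizer. Write $\hat\omega_e^B$ for its $e$th coordinate, and put

$$
I^B=\mathbb E\operatorname{Cov}(T^B\mid X,Y_{B^c}),\qquad F_e^B=\min_{v_e=1}v^TI^Bv .
$$

The choice $B=e$ is the analogue of the Gaussian pair regression. The choice $B=[p]$ gives the maximum likelihood estimator. Our procedure lies between them.

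**Step 1.** Let $B$ be the set of vertices within distance $R_n=\lfloor\frac12\log_d\log n\rfloor$ of $e$.

**Step 2.** Solve the concave problem (4) and report $\hat\omega_e^B$.

There is no tuning parameter, and different edges can be handled in parallel.

## 3 Asymptotic Normality and Efficiency of the Estimator

Fix integers $d\ge3$, $s\ge1$ and constants $\beta,h>0$, $M\ge1$. Let $\mathcal M$ be the class of models satisfying the following conditions.

1. The graph has maximum degree at most $d$, and $|\omega_{ij}|\le\beta$.
2. Each $X_{[i]}$ has at most $s$ coordinates, and $\|\gamma_i\|_1\le h$.
3. For each $i$, $\lambda_{\min}(\mathbb EX_{[i]}X_{[i]}^T)\ge1/M$.

Constants $c,C>0$ below do not depend on $n,p,q$ or on the member of $\mathcal M$. The first result holds at every interaction strength.

**Theorem 1.** *If $|B|^5=o(n)$, then uniformly over $\mathcal M$,*

$$
\sqrt{nF_e^B}\,(\hat\omega_e^B-\omega_e)\overset D\to N(0,1),\qquad \cosh^{-4}(\beta d+h)\le F_e^B\le F_e\le1 .
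$$

*In particular, the maximum likelihood estimator is efficient over $\mathcal M$ when $p^5=o(n)$.*

Below the uniqueness threshold, a small neighborhood carries almost all the information.

**Theorem 2.** *Suppose $(d-1)\tanh\beta<1$. As $n\to\infty$, with $p$ and $q$ arbitrary, the procedure of Section 2.2 is efficient over $\mathcal M$. With probability tending to one, it can be computed to accuracy $1/n$ in $n^{1+o(1)}$ arithmetic operations per edge.*

**Remark 1.** The proof shows that the observed information in (4) estimates $I^B$ consistently. Theorem 2 therefore gives confidence intervals of the efficient length.

**Remark 2.** If the graph is unknown, any method that recovers it with probability tending to one may be run first on the same data, and (3) is unchanged. Without covariates, the method of Bresler (2015) does this when the interactions are bounded away from zero and $\log p=o(n)$.

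## 4 A Computational Barrier beyond the Uniqueness Threshold

Suppose now that $(d-1)\tanh\beta>1$. Let $m_*$ be the unique solution in $(0,1)$ of

$$
m=\tanh\{(d-1)\operatorname{artanh}(m\tanh\beta)\}, \tag{5}
$$

and define

$$
\rho=\frac1{1-m_*^4}>1 .
$$

We assume that unique signatures exist, in the following weak sense. A probability is *negligible* if it decays faster than every inverse power of the security parameter $\kappa$.

4. There are a deterministic polynomial-time verifier and, for each $\kappa$, a random public key $pk$. Keys and signatures have lengths given by fixed polynomials in $\kappa$. For every polynomial $N_0$ and all large $\kappa$:
   - for every key and every message $i\in[N_0(\kappa)]$, the verifier accepts exactly one signature $\sigma_i$;
   - a polynomial-size circuit given $pk$ and all $\sigma_{i'}$ with $i'\in[N_0(\kappa)]\setminus\{i\}$ finds $\sigma_i$ with negligible probability, uniformly in $i$.

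Such schemes have been constructed from the RSA assumption (Micali, Rabin and Vadhan 1999) and from assumptions of Diffie–Hellman type (Lysyanskaya 2002).

**Theorem 3.** *Suppose $(d-1)\tanh\beta>1$ and Condition 4 holds. Let $n,p\to\infty$ with $n\le p^A$ for some fixed $A$. For every randomized polynomial-time estimator and every $z>0$,*

$$
\liminf\ \sup_{\mathcal M,\,e}\ \mathbb P\Big\{\sqrt{nF_e}\,|\hat\omega_e-\omega_e|>z\Big\}\ \ge\ \mathbb P\{|N(0,\rho)|>z\}. \tag{6}
$$

*This remains true if the supremum is restricted to models without covariates and the estimator is told every parameter except $\omega_e$ to $p$ binary digits.*

Theorems 1–3 together locate the transition.

**Corollary 1.** *Assume Condition 4, and let $p\to\infty$ with $p^5=o(n)$ and $n\le p^A$. An efficient estimator over $\mathcal M$ exists for every $\beta$. A polynomial-time efficient estimator exists if $(d-1)\tanh\beta<1$, and none exists if $(d-1)\tanh\beta>1$.*

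**Remark 3.** For $d=4$, the factor $\rho$ is about $2$ at $\beta=1/2$ and about $48$ at $\beta=1$. As $\beta\to\infty$, (5) gives $\operatorname{artanh}m_*=(d-1)\beta+o(1)$, so $\rho\sim e^{2(d-1)\beta}/8$. By Theorem 1, pair regression loses at most a factor $\cosh^4(\beta d+h)$. For large $\beta$, the worst-case price of polynomial time is thus $e^{\Theta(\beta d)}$.

**Remark 4.** Applying (6) to the midpoint of an interval gives the corresponding bound for inference. A polynomial-time confidence interval with uniform asymptotic coverage must, in the worst case, exceed the efficient length by a factor of at least $\sqrt\rho-o(1)$.

**Remark 5.** The lower bound is conditional and concerns the worst case over $\mathcal M$. Some complexity assumption is to be expected, since the likelihood can be approximated in polynomial time if $\mathrm P=\mathrm{NP}$. We do not treat the boundary $(d-1)\tanh\beta=1$, and we do not claim that $\rho$ is the exact loss.

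The hard models have a nearly balanced global label $b=\pm1$ with $\mathbb E(T_e\mid b)\approx m_*^2b$. The information $F_e\approx1$ splits into $1-m_*^4$ within labels and $m_*^4$ between labels. To use the second part, one must know the label probabilities at $\omega_e=0$ with error $o(n^{-1/2})$. We make these probabilities depend on signatures that do not appear in the sample.

## 5 Proof of Main Theorems

### 5.1 Proof of Theorem 1

Put $c_1=\cosh^{-2}(\beta d+h)$. Given $X$ and any set of other spins, a spin has variance at least $c_1$ and takes each value with probability at least $c_1/4$.

**(1).** We first bound the information. For a vector $v$ indexed like $\theta^B$ and for $i\in B$, let $L_i=\sum_{j\sim i}v_{ij}Y_j+v_i^TX_{[i]}$ be the coefficient of $Y_i$ in $v^TT^B$. If $U\subset B$ contains no edge, its spins are independent given $(X,Y_{U^c})$. Hence

$$
v^TI^Bv\ge\mathbb E\operatorname{Var}(v^TT^B\mid X,Y_{U^c})\ge c_1\sum_{i\in U}\mathbb EL_i^2. \tag{7}
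$$

Given $X$, every configuration of the neighbors of $i$ has probability at least $(c_1/4)^d$. Comparison with uniform signs and Condition 3 give $\mathbb EL_i^2\ge c(\sum_jv_{ij}^2+\|v_i\|^2)$. Partitioning $B$ into $d+1$ independent sets and averaging (7), we obtain

$$
\lambda_{\min}(I^B)\ge c. \tag{8}
$$

If $e=\{i,j\}$ and $v_e=1$, then $\mathbb EL_i^2\ge\mathbb E\operatorname{Var}(L_i\mid X,Y_{-j})\ge c_1$. Taking $U=\{i\}$ gives $F_e^B\ge c_1^2$. Conditioning reduces expected variance, so $F_e^B\le F_e$. Finally $F_e\le\operatorname{Var}(T_e)\le1$.

**(2).** Let $k\le(d+s)|B|$ be the dimension of $\theta^B$. Let $S_n$ be the gradient of the objective in (4) at the truth, and let $H_n(\cdot)$ be its negative Hessian. All statistics are bounded by one, so

$$
\mathbb E\|S_n\|^2\le k/n,\qquad \mathbb E\|H_n(\theta^B)-I^B\|_F^2\le k^2/n .
$$

The derivative of $H_n$ is a third central moment. Thus $H_n$ is $8k^{3/2}$-Lipschitz in spectral norm. By (8), with probability tending to one, $\lambda_{\min}(H_n)\ge c$ throughout a ball of radius $ck^{-3/2}$ around $\theta^B$.

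Since $\|S_n\|=o_P(k^{-3/2})$, concavity gives a unique maximizer with $\|\hat\theta^B-\theta^B\|=O_P(\sqrt{k/n})$. Expanding the score equation,

$$
\hat\theta^B-\theta^B=(I^B)^{-1}S_n+O_P(k^{5/2}/n).
$$

The remainder is $o_P(n^{-1/2})$. The $e$th coordinate of the first term is an average of independent centered variables with variance $1/F_e^B\ge1$, each bounded by $C\sqrt k$. The Berry–Esseen theorem finishes the proof. The same bounds give $\|H_n(\hat\theta^B)-I^B\|=o_P(1)$. ∎

### 5.2 Proof of Theorem 2

Let $\alpha=(d-1)\tanh\beta<1$. Let $\pi(i,j)$ be the sum of $(\tanh\beta)^{\text{length}}$ over self-avoiding paths from $i$ to $j$, with $\pi(i,i)=1$. Counting paths gives

$$
\sum_{j:\,\operatorname{dist}(i,j)\ge r}\pi(i,j)\le C\alpha^r. \tag{9}
$$

**Lemma 1.** *Condition on $X$ and on any set of spins. Let $U,D$ be disjoint sets of the remaining spins. The laws of $Y_U$ given two values of $Y_D$ differ in total variation by at most $C\sum_{i\in U,j\in D}\pi(i,j)$.*

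By Lemma 1, the conditional covariance of two statistics is at most $C\sum\pi(i,j)$ in absolute value, where $i$ and $j$ range over their respective spins. This is trivially true if they share a spin. Each spin occurs in at most $d+s$ statistics. Hence (9) bounds the absolute row sums of $I^B$, and $\|I^B\|\le C$.

We show that $F_e^B-F_e\to0$ uniformly. Let $v$ attain the minimum defining $F_e^B$. By (8), $\|v\|\le C$. Define the distance of a parameter from $e$ as the smallest distance of its spins from $e$.

Fix $J$ and integers $0=r_0<r_1<\dots<r_J$, to be specified, and take $n$ so large that $R_n\ge r_J$. For some $j<J$, the part $v_{\rm mid}$ of $v$ at distances in $(r_j,r_{j+1}]$ has squared norm at most $C/J$. Write $v=v_{\rm in}+v_{\rm mid}+v_{\rm out}$ accordingly.

The function $f=v_{\rm in}^TT^B$ involves only the set $U$ of spins at distance at most $r_j+1$, and $|f|\le C|U|^{1/2}$. The function $v_{\rm out}^TT^B$ involves only the set $D\supset B^c$ of spins at distance greater than $r_{j+1}$. Therefore

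$$
\begin{aligned}
(v_{\rm in}+v_{\rm out})^TI^B(v_{\rm in}+v_{\rm out})&\ge\mathbb E\operatorname{Var}(f\mid X,Y_D)\\
&=\mathbb E\operatorname{Var}(f\mid X)-\mathbb E\operatorname{Var}\{\mathbb E(f\mid X,Y_D)\mid X\}\\
&\ge F_e-C|U|^3\alpha^{2(r_{j+1}-r_j)} .
\end{aligned}
$$

The last line uses $(v_{\rm in})_e=1$, Lemma 1 and (9). Since $|U|\le Cd^{r_j}$, the radii can be chosen in advance, independently of the model, so that the subtracted term is at most $1/J$. The triangle inequality now gives

$$
(F_e^B)^{1/2}\ge(F_e-1/J)_+^{1/2}-CJ^{-1/2}.
$$

As $J$ is arbitrary and $c\le F_e^B\le F_e$, we have $F_e^B/F_e\to1$. Also $|B|=O(\sqrt{\log n})$, so Theorem 1 proves efficiency.

One gradient evaluation costs $n2^{|B|}k^{O(1)}=n^{1+o(1)}$ operations. Run gradient ascent from zero with step $1/k$. Its objective error after $t$ steps is $O(k^2/t)$. After $O(k^5)$ steps it therefore enters, and stays in, the ball of strong concavity found in Section 5.1. Another $O(k\log n)$ steps give accuracy $1/n$. ∎

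#### 5.2.1 Proof of Lemma 1

Conditioning produces an Ising model on a subgraph with some fields $(h_j)$. Put $\eta_i=\operatorname{artanh}\mathbb EY_i$. Changing $Y_i$ from $-1$ to $1$ one incident edge at a time gives Weitz's identity

$$
\eta_i=h_i+\sum_{l\sim i}\operatorname{artanh}\big(\tanh\omega_{il}\,\tanh\eta_l^{(l)}\big).
$$

Here $\eta_l^{(l)}$ is computed with $i$ deleted, with $\omega_{il'}$ added to the field of each neighbor $l'<l$ and subtracted from the field of each neighbor $l'>l$.

Each summand is $(\tanh\beta)$-Lipschitz in $\eta_l^{(l)}$. Induction on the number of vertices gives $|\partial\eta_i/\partial h_j|\le\pi(i,j)$ for all fields. Hence $|\operatorname{Cov}(Y_i,Y_j)|\le\pi(i,j)$ under every conditioning.

Flipping one conditioned spin $j$ consequently changes $\mathbb P(Y_i=1)$ by at most $\pi(i,j)/c_1$. The lemma follows by changing the spins of $D$ one at a time and coupling the spins of $U$ one at a time. ∎

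### 5.3 Proof of Theorem 3

The proof uses Lemma 3 of Section 6, which turns a Boolean circuit into a member of $\mathcal M$. Fix $z,\varepsilon>0$ and positive integers $J,K$. Take $m$ and $a$ from that lemma, and set

$$
N=30n,\qquad u_j=2zj/\sqrt n,\quad j=0,\dots,J .
$$

All numerical operations below are carried out with exponentially small error in $p$, which does not affect any limit.

**(1). The hard models.** Draw a public key $pk$ and an independent uniform binary vector $\xi$ as long as a signature. We refer to $(pk,\xi)$ as the key. Label the first $KN$ messages by pairs $(k,i)\in[K]\times[N]$, and put

$$
\chi_{ki}=(-1)^{\langle\xi,\sigma_{ki}\rangle},\qquad\bar\chi_k=\frac1N\sum_{i=1}^N\chi_{ki}.
$$

Let the circuit $\mathcal C$ take a sign $b$ and a string $w=(i_k,s_k)_{k\le K}$. It accepts if, for every $k$, we have $i_k\in[N]$, the verifier accepts $s_k$ for the message $(k,i_k)$, and $(-1)^{\langle\xi,s_k\rangle}=b$.

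This circuit can be built from the key. It has at most $\kappa^{c_0}$ wires for a constant $c_0$, provided $\log_2(KN)\le\kappa$. We take $\kappa=\lfloor p^{a/c_0}\rfloor$, so that $p$ and $KN$ are polynomially bounded in $\kappa$.

The set $W_b$ of accepted strings with sign $b$ has $\prod_kN(1+b\bar\chi_k)/2$ elements. Thus

$$
\Lambda:=\log\frac{|W_+|}{|W_-|}=2\sum_{k=1}^K\operatorname{artanh}\bar\chi_k. \tag{10}
$$

**Lemma 2.** *Let $S\subset[K]\times[N]$ be chosen independently of the key. A polynomial-size circuit given the key, $S$ and the signatures in $S$ has advantage $o(1)$ in distinguishing $(\chi_{ki})_{(k,i)\notin S}$ from independent fair signs. The circuit may also use an independent random string with an arbitrary law.*

Call the signs *balanced* if $\max_k|\bar\chi_k|\le n^{-1/3}$. Lemma 2 with $S=\emptyset$ shows that this has probability $1-o(1)$. For a key with balanced signs, let $P_u$ be the models that Lemma 3 associates with $\mathcal C$. Part 3 of that lemma gives, uniformly over these keys and over $j$,

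$$
F_e=1-o(1)\quad\text{under }P_{u_j}. \tag{11}
$$

**(2). Simulating the data from half of the signatures.** For each $k$, draw $15n$ independent uniform indices in $[N]$. Let $S$ be the set of messages drawn. It contains at most half of the messages.

Fix a key with balanced signs. With probability $1-o(1)$, every $k$ has at least $6n$ draws of each sign. Combining them in order gives $6n$ independent uniform elements of each of $W_+$ and $W_-$. This uses only the signatures in $S$.

In the notation of Lemma 3, let $\nu_{b\tau}$ be the average of $\nu(\cdot\mid b,\tau,w)$ over $w\in W_b$, and let $\bar\psi_{b\tau}$ be the mean of $\psi$ under $\nu_{b\tau}$. By part 2 of that lemma, we can produce $3n$ independent draws from each of the four laws $\nu_{b\tau}$. We use them as follows.

- Average $\psi$ over the first $n$ draws to obtain $\hat\psi_{b\tau}$. Since $\psi=1+O(p^{-a})$ everywhere,

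$$
\hat\psi_{b\tau}-\bar\psi_{b\tau}=O_P(p^{-a}n^{-1/2})=o_P(n^{-1/2}). \tag{12}
$$

- Accept each of the other $2n$ draws with probability $0.9\,\psi(y)$. With probability $1-o(1)$, this leaves a list of $n$ independent draws from the law proportional to $\psi\,\nu_{b\tau}$.

Use arbitrary default values if a step fails. Let $\mathcal V$ consist of the key, $S$, the signatures in $S$, the four estimates and the four lists. It does not depend on $u$.

Now compute $\Lambda$ from all the signs by (10), with $\Lambda=0$ if (10) is undefined. Draw $n$ independent pairs $(b^{(\ell)},\tau^{(\ell)})$ with probabilities proportional to

$$
e^{b\Lambda/2}\,(1+m^2b\tau)\,e^{u\tau}\,\hat\psi_{b\tau}. \tag{13}
$$

Let $Y^{(\ell)}$ be the next unused element of the list for $(b^{(\ell)},\tau^{(\ell)})$.

With $\bar\psi$ in place of $\hat\psi$, these would be independent draws from the law in part 1 of Lemma 3. By (12) and Pinsker's inequality, using $\hat\psi$ changes their joint law by $o(1)$ in total variation. Also $np^{-A-1}\to0$. So, for each key with balanced signs, the simulated sample is within $o(1)$ of $P_u^{\otimes n}$, uniformly.

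Run the estimator on this sample with $u=u_j$, supplying the graph and the other parameters. Record whether

$$
\sqrt n\,|\hat\omega_e-u_j|\ge z. \tag{14}
$$

The entire computation is a circuit of the kind covered by Lemma 2. Therefore the probability of (14) changes by $o(1)$ if the signs outside $S$ are replaced by independent fair signs when computing $\Lambda$. Call this modified experiment $Q_j$. By the same lemma, the signs are still balanced with probability $1-o(1)$.

**(3). The modified experiments.** We bound the distance between $Q_j$ and $Q_{j+1}$, viewed as laws of $\mathcal V$ and the pairs $(b^{(\ell)},\tau^{(\ell)})$. These determine the input of the estimator.

For balanced signs, (10) gives $\sqrt n\Lambda=2\sqrt n\sum_k\bar\chi_k+O(n^{-1/2})$. Given $\mathcal V$, the sum contains at least $KN/2$ independent fair signs. By the central limit theorem, $\sqrt n\Lambda$ can be coupled, with error $o_P(1)$, to a conditionally normal variable whose variance is at least

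$$
\frac{4n}{N^2}\cdot\frac{KN}2=\frac K{15}.
$$

By (13), the log odds of $b^{(\ell)}$ equal $\Lambda+c_{\mathcal V}(u)$ for a function with $|c_{\mathcal V}'|\le2$. By Pinsker's inequality, the law of $n$ independent signs is $\sqrt n$-Lipschitz in total variation as a function of their log odds. We may therefore replace $\sqrt n\Lambda$ by the normal variable at a cost of $o(1)$.

Passing from $u_j$ to $u_{j+1}$ amounts to shifting that normal variable by at most $4z$. Hence the two laws of $(\mathcal V,b^{(1)},\dots,b^{(n)})$ differ by at most $7z/\sqrt K+o(1)$.

Given these variables, the $\tau^{(\ell)}$ are independent, and their laws do not involve $\Lambda$. Each follows an exponential family with natural parameter $u$ and variance $1-m^4+o(1)$. The log likelihood ratio between $u_{j+1}$ and $u_j$ is thus asymptotically $N(-\sigma^2/2,\sigma^2)$ under $u_j$, where $\sigma^2=4z^2(1-m^4)$. This holds uniformly in the conditioning variables. Writing $\Phi$ for the standard normal distribution function, we conclude that

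$$
1-\mathrm{TV}(Q_j,Q_{j+1})\ge2\Phi\big(-z\sqrt{1-m^4}\big)-\frac{7z}{\sqrt K}-o(1). \tag{15}
$$

**(4). Conclusion.** The midpoint of $u_j$ and $u_{j+1}$ is at distance $z/\sqrt n$ from each. Hence

$$
Q_j\{\sqrt n(\hat\omega_e-u_j)\ge z\}+Q_{j+1}\{\sqrt n(\hat\omega_e-u_{j+1})<-z\}\ge1-\mathrm{TV}(Q_j,Q_{j+1}).
$$

Sum over $j<J$ and use (15). For some $j$, the event (14) has $Q_j$-probability at least

$$
\frac J{J+1}\Big\{2\Phi\big(-z\sqrt{1-m^4}\big)-\frac{7z}{\sqrt K}\Big\}-o(1).
$$

By part (2), the same bound holds under $P_{u_j}^{\otimes n}$ on average over keys with balanced signs. It therefore holds for at least one such key. By (11), it bounds the left side of (6) at any level $z'<z$. Letting $J,K\to\infty$, $\varepsilon\to0$ and $z\downarrow z'$ proves the theorem. ∎

#### 5.3.1 Proof of Lemma 2

This is the standard passage from unique signatures to pseudorandom bits (Micali, Rabin and Vadhan 1999). We use the theorem of Goldreich and Levin (1989). It states that if a polynomial-size circuit predicts $\langle\xi,\sigma\rangle\bmod2$ from $(Z,\xi)$ with inverse-polynomial advantage, where $\xi$ is uniform and independent of $(Z,\sigma)$, then a polynomial-size circuit finds $\sigma$ from $Z$ with inverse-polynomial probability.

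Suppose the advantage in the lemma is at least a constant along a subsequence. By averaging, fix $S$ and the auxiliary string so that this remains true, and build them into the circuit. Replace the signs outside $S$ by fair signs one at a time. One replacement changes the acceptance probability by at least $c/(KN)$.

This yields a predictor of one sign $\chi_{ki}$ from $pk$, $\xi$ and the other signatures, with inverse-polynomial advantage. The Goldreich–Levin theorem then recovers $\sigma_{ki}$, contradicting Condition 4. ∎

## 6 A Key Lemma

The following lemma uses no complexity assumption. It places an arbitrary counting problem inside an Ising model anywhere beyond the uniqueness threshold, in such a way that the nuisance parameters cost almost no information.

**Lemma 3.** *Suppose $(d-1)\tanh\beta>1$, and let $\varepsilon>0$. There are $m\in(0,1)$ with $|m-m_*|<\varepsilon$ and $a\in(0,1)$ such that the following holds for every $A>0$ and all large $p$.*

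*Let $\mathcal C$ be a Boolean circuit with at most $p^a$ wires and input $(b,w)$, where $b=\pm1$. Suppose that both sets $W_b=\{w:\mathcal C\text{ accepts }(b,w)\}$ are nonempty. Then there are models $P_u\in\mathcal M$, $|u|\le\beta$, on $p$ spins and without covariates, which differ only in one interaction $\omega_e=u$. There are also a function $\psi(y)=1+O(p^{-a})$ and laws $\nu(\cdot\mid b,\tau,w)$ on $\{y:T_e(y)=\tau\}$ with the following properties, uniformly in $\mathcal C$.*

1. *The model $P_u$ is within $p^{-A-1}$ in total variation of the law of $y$ when $(b,\tau,w,y)$, with $w\in W_b$, is drawn with probability proportional to*
$$
(1+m^2b\tau)\,e^{u\tau}\,\psi(y)\,\nu(y\mid b,\tau,w).
$$
2. *Given $\mathcal C$, a circuit of size polynomial in $p$ can list the graph and the parameters other than $\omega_e$, evaluate $\psi$, and draw from $\nu(\cdot\mid b,\tau,w)$ for a supplied $w\in W_b$, all with error at most $2^{-p}$. It uses an auxiliary random string whose law does not depend on $\mathcal C$.*
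3. *Under $P_u$,*
$$
F_e=1-O\big(p^{-a}+|u|+\big|\log(|W_+|/|W_-|)\big|\big).
$$

## 7 Appendix

### 7.1 Two Known Constructions

For $\phi=\pm1$ and $y\in\{-1,1\}^t$, write $Q^m_\phi(y)=\prod_{i=1}^t(1+\phi my_i)/2$. An *$(m,t,\delta)$-gadget* is an Ising model with zero fields, degrees at most $d$ and interactions bounded by $\beta$, together with $t$ terminals of degree at most $d-1$. The joint law of the terminals is required to be

$$
\psi_0(y)\,\frac{Q^m_+(y)+Q^m_-(y)}2,\qquad\max_y|\psi_0(y)-1|\le\delta. \tag{16}
$$

**Proposition 1** (Galanis, Štefankovič and Vigoda 2016; Cai et al. 2016). *If $(d-1)\tanh\beta>1$, there are $m_0\in(0,1)$ and $c_2$ such that, for all $t\ge1$ and $\delta\in(0,1/2)$, an $(m_0,t,\delta)$-gadget exists with at most $(t/\delta)^{c_2}$ vertices.*

This is the zero-field antiferromagnetic Ising case of what Cai et al. call balanced nearly-independent phase-correlated spins. We apply it at a rational interaction strength between the threshold and $\beta$, and keep the terminals on one side of their bipartite graph. Spin-flip symmetry makes the two terminal means opposite.

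A *sharing* of a sign is a list of five signs whose product is that sign. We identify bits with signs.

**Proposition 2** (Ishai, Sahai and Wagner 2003, with privacy threshold two). *A Boolean circuit can be converted in polynomial time into a circuit of AND, NOT and XOR gates, larger by a constant factor, that takes sharings of the inputs and fair random bits and returns a sharing of the output. If the input sharings are independent and uniform, then the output sharing is uniform among sharings of the correct value, and the joint law of any two wires does not depend on the original input.*

### 7.2 Proof of Lemma 3

**(1). Choice of $m$.** Take an $(m,(d-1)t,\delta)$-gadget. Add $t$ new terminals, each joined with interaction $\beta$ to its own $d-1$ old terminals. Under $Q_\phi^m$, summing out the old terminals gives a new terminal $y$ a weight proportional to $(1+\phi ym\tanh\beta)^{d-1}$. The total weight is the same for both values of $\phi$.

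We thus obtain an $(m',t,4\delta)$-gadget, where $m'$ is the right side of (5). In the variable $\operatorname{artanh}m>0$, this map is increasing, bounded and strictly concave, with slope greater than one at zero. Its iterates converge to $m_*$. After a fixed number of iterations, Proposition 1 therefore holds with some $m$ satisfying $|m-m_*|<\varepsilon$ and a larger $c_2$. Fix $0<a<1/(2+4c_2)$.

**(2). Masking the circuit.** Apply Proposition 2 to $\mathcal C$. Append gates that multiply the five output shares. If $b_1,\dots,b_5$ are the shares of the input $b$, also append gates computing two wires

$$
o_1=b_1b_2,\qquad o_2=b_3b_4b_5 .
$$

Then $o_1o_2=b$, but no gate combines these two wires.

Using trees of NOT gates, give each gate its own copies of its inputs. Then express each XOR gate through a fixed number of AND and NOT gates. The resulting circuit has $L=O(p^a)$ wires, each belonging to a bounded number of gates.

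The *neighborhood* of a wire consists of that wire and all wires sharing a gate with it. Because of the copying, the values on a neighborhood are determined by one wire, or by the inputs of one gate, of the circuit before copying.

Let $\mathcal A$ be the set of wire assignments that satisfy all gates and accept. Each accepted $(b,w)$ gives the same number of elements of $\mathcal A$, one for each choice of sharings and random bits. When this choice is uniform,

$$
\text{the law of each neighborhood does not depend on the accepted }(b,w). \tag{17}
$$

For the wires and gates of Proposition 2, this is the stated privacy property. The gates decoding the output see only a uniform sharing of "accept". The gates computing $o_1$ or $o_2$ see only a proper subset of the shares of $b$.

**(3). A quadratic penalty.** In $0/1$ variables, assign the following penalties:

- $xx'-2(x+x')x''+3x''$ for an AND gate with inputs $x,x'$ and output $x''$;
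- $(x+x'-1)^2$ for a NOT gate;
- $1-x$ for acceptance.

Each is a nonnegative integer that vanishes exactly when its constraint holds.

Take $L$ copies of this system. Fix a bounded-degree expander on $[L]$ in which every set $U$ with $|U|\le L/2$ has at least $|U|$ outgoing edges. For each wire, add penalties $(x-x')^2$ between its copies along this expander. Write the total penalty as $H(\phi)$, with $\phi\in\{-1,1\}^{L^2}$. Its zeros are the replicated elements of $\mathcal A$, which we identify with $\mathcal A$.

Suppose $H(\phi)=k\ge1$, and let $\bar\phi$ give each wire a majority value of its copies. By expansion, the number of coordinates where $\phi$ differs from the replication of $\bar\phi$ is at most the expander part of the penalty. In particular it is at most $k$.

If $\bar\phi\notin\mathcal A$, each of the $L$ copies either differs from $\bar\phi$ or violates a constraint. In that case $k\ge L$. Thus $\bar\phi$ has at most $\max(|\mathcal A|,2^k)$ possible values, and

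$$
\#\{\phi:H(\phi)=k\}\le|\mathcal A|\,2^k(L^2+1)^k\le|\mathcal A|(4L^2)^k .
$$

Since $L^2\le p$, every $\lambda\ge(A+3)\log p$ satisfies

$$
\sum_{\phi\notin\mathcal A}e^{-\lambda H(\phi)}\le8p^{-A-2}|\mathcal A|. \tag{18}
$$

**(4). The Ising model.** Choose a small constant $\zeta>0$ such that the solutions of

$$
\tanh\zeta=m^2\tanh\beta_1=m\tanh h_1
$$

satisfy $\beta_1\le\beta$ and $h_1\le h$. Let $\lambda$ be the smallest multiple of $4\zeta$ that is at least $(A+3)\log p$. The coefficients of $H$ in the sign variables are multiples of $1/4$. Up to a constant, $-\lambda H$ is therefore a sum of terms $\pm\zeta\phi_v\phi_{v'}$ and $\pm\zeta\phi_v$. Each coordinate $v$ occurs in $O(\log p)$ terms.

Replace every $v$ by a copy of one $(m,t,p^{-3a})$-gadget, with $t=O(\log p)$ large enough. Using each terminal at most once, add:

- an edge of interaction $\pm\beta_1$ between gadgets $v$ and $v'$ for each term $\pm\zeta\phi_v\phi_{v'}$;
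- a field $\pm h_1$ at a terminal of gadget $v$ for each term $\pm\zeta\phi_v$;
- the edge $e=\{e_1,e_2\}$, of interaction $u$, between the gadgets of the first copies of $o_1$ and $o_2$.

There are at most $L^2p^{4ac_2}\le p$ spins. Add isolated spins with zero field to reach exactly $p$. This defines $P_u\in\mathcal M$.

Let $\psi$ be the product over all gadgets of the factors $\psi_0$ in (16). Then $\psi=1+O(p^{-a})$. Expand each mixture in (16) as a sum over $\phi_v$. Under $\prod_vQ^m_{\phi_v}$, the weight of an added edge other than $e$ has mean

$$
\cosh\beta_1\,(1\pm m^2\phi_v\phi_{v'}\tanh\beta_1)\ \propto\ e^{\pm\zeta\phi_v\phi_{v'}} .
$$

Likewise, the weight of an added field has mean proportional to $e^{\pm\zeta\phi_v}$. Hence

$$
P_u(y)\ \propto\ e^{uT_e(y)}\,\psi(y)\sum_\phi e^{-\lambda H(\phi)}\,\mathsf K(y\mid\phi), \tag{19}
$$

where $\mathsf K(\cdot\mid\phi)$ is the following probability law. The terminals follow $\prod_vQ^m_{\phi_v}$, tilted by the added fields and by the added edges other than $e$. They form independent pairs and singletons. The interior of each gadget follows its conditional law given its own terminals. Isolated spins are independent fair signs.

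**(5). Proof of parts 1 and 2.** By (18), restricting the sum in (19) to $\mathcal A$ changes $P_u$ by at most $p^{-A-1}$ for large $p$. For $\phi\in\mathcal A$, the spins $Y_{e_1}$ and $Y_{e_2}$ are independent under $\mathsf K$, with means $mo_1$ and $mo_2$. So

$$
\mathsf K(T_e=\tau\mid\phi)=(1+m^2b\tau)/2 .
$$

Define $\nu(\cdot\mid b,\tau,w)$ by drawing the sharings and random bits uniformly, evaluating the circuit to obtain $\phi$, and drawing from $\mathsf K(\cdot\mid\phi)$ conditioned on $T_e=\tau$. Part 1 follows.

The gadget does not depend on $\mathcal C$, and it has only $2^t=p^{O(1)}$ terminal patterns. Its graph, a table of $\psi_0$ and the digits of the required constants can be built into a polynomial-size circuit. Let the auxiliary string contain fair bits and, for each terminal pattern, $p$ independent draws of the interior given that pattern. The circuit samples the terminals directly and looks up an unused interior for each gadget. This proves part 2.

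**(6). Proof of part 3.** Let $\nu_0$ be the law obtained by drawing a fair sign $b$, then a uniform $\phi\in\mathcal A$ with that sign, then $y$ from $\mathsf K(\cdot\mid\phi)$. By (18) and (19), we have $P_u(y)\ge(1-\delta)\nu_0(y)$ for all $y$, where

$$
\delta=O\big(p^{-a}+|u|+\big|\log(|W_+|/|W_-|)\big|\big).
$$

Consequently $\operatorname{Var}_{P_u}(g)\ge(1-\delta)\operatorname{Var}_{\nu_0}(g)$ for every function $g$.

Under $\nu_0$, the statistic $T_e$ has mean zero and variance one. We claim that it is orthogonal to every other statistic $T_f$.

First suppose $T_f$ involves only the gadget containing $e_1$. Then

$$
\mathbb E(T_eT_f\mid\phi)=mo_2\,\mathbb E(Y_{e_1}T_f\mid\phi).
$$

The last factor is determined by the neighborhood of $o_1$, hence by $b_1,b_2$. Since $b$ is fair, its five shares are independent fair signs. Thus $o_2$ is independent of that factor and has mean zero. The gadget containing $e_2$ is treated in the same way.

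In all remaining cases, $T_f$ belongs to another gadget, to an added edge, or to an isolated spin. Given $\phi$, it is independent of $(Y_{e_1},Y_{e_2})$. Therefore

$$
\mathbb E(T_eT_f\mid\phi)=m^2b\,\mathbb E(T_f\mid\phi).
$$

The last factor is determined by one neighborhood, so it is independent of $b$ by (17). The expectation is again zero, which proves the claim.

It follows that $\operatorname{Var}_{\nu_0}(v^TT)\ge1$ whenever $v_e=1$. By (2), $1-\delta\le F_e\le1$. ∎
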